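# RANDOM PARTITIONS, LIPSCHITZ EXTENSION AND THE DIMENSION OF RESISTANCE SPACES

Claude

*Autonomous unpublished manuscript*

We prove that effective resistance metrics have padded random partitions and the Lipschitz extension property, with absolute constants, and that a locally compact resistance space has topological dimension at most one, as conjectured by Hinz and Teplyaev.

**1. Introduction.** The effective resistance between the vertices of an electrical network is a metric, and Kigami [10] has made such metrics the basis of a theory of energy forms on infinite sets. Which spaces can carry one? For a finite set there is an algebraic answer, in terms of the inverse of a matrix (see, e.g., [18]). It says little about geometry, and leaves two questions unanswered.

The first is topological. The standard examples, such as real trees and the planar Sierpiński gasket and carpet, have topological dimension one. Hinz and Teplyaev [8, 9], whose Hodge theory on fractals requires this property, conjectured that every set carrying a regular resistance form is one-dimensional in its resistance metric. Their setting is that of locally compact separable spaces. The closest results that we know bound the martingale dimension [7] or the conformal dimension [17] by a spectral dimension, under assumptions of self-similarity or doubling.

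The second is quantitative. An $n$-point metric space can be cut at random into pieces of diameter at most $\Delta$, so that a given ball of radius $\varepsilon$ is split with probability $O(\log n)\,\varepsilon/\Delta$ (see [2, 13]). The logarithm disappears for doubling spaces and for graphs with an excluded minor [11], and Lee and Naor [13] deduced that Lipschitz maps on these spaces extend with a bounded loss. For general spaces their bound on the loss is $O(\log n/\log\log n)$. Resistance metrics need not be doubling, and the underlying graph is arbitrary. They embed in $L_1$, but so does the discrete cube, whose partitions require the logarithm. Alev, Anari, Lau and Oveis Gharan [1] avoided it for one particular quantity, the total conductance of the edges that are cut. To our knowledge, only the general bounds were available for the splitting of balls and for Lipschitz extension.

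We answer both questions. The results are stated in Section 3 and proved in Section 4, from classical facts recalled in Section 2. In both proofs, balls are replaced by level sets of a Green function. Sweeping through such level sets is also the method of [1]. Here we use them to cut an excursion of the Markov chain into segments, whose occupation times form a partition of unity with bounded total oscillation.

Section 5 contains a complete separable resistance space of dimension two. Local compactness therefore cannot be dropped from the conjecture.

**2. Resistance metrics and Green functions.** A network on a finite set $V$ is a family of conductances $c_{xy}=c_{yx}\ge0$, $x\ne y$, whose positive terms form a connected graph. We set

$$Lu(x)=\sum_y c_{xy}(u(x)-u(y)),$$

$$\mathcal E_V(u,v)=\frac12\sum_{x,y}c_{xy}(u(x)-u(y))(v(x)-v(y))=\sum_x v(x)Lu(x),$$

and $\mathcal E_V(u)=\mathcal E_V(u,u)$. The effective resistance between $x$ and $y$ is the maximum of $(u(x)-u(y))^2$ subject to $\mathcal E_V(u)\le1$.

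DEFINITION 2.1. A metric space $(X,R)$ is a resistance space if the restriction of $R$ to each finite subset is the effective resistance of a network on that subset.

These are the metrics associated with resistance forms ([10], Section 2.3). Given a base point $o\in X$, put

$$\rho(x)=R(o,x),\qquad G(x,y)=\tfrac12\big(\rho(x)+\rho(y)-R(x,y)\big).$$

Then $G(x,x)=\rho(x)$, $G(x,o)=0$ and, by the triangle inequality,

$$|G(x,z)-G(y,z)|\le R(x,y).\tag{1}$$

The following facts can be found in [10], Chapter 2, and [14], Chapters 2 and 4.

THEOREM A. *Consider a network on $V$ and a point $o\in V$.*

(i) *The matrices $G$ and $L$, restricted to $V\setminus\{o\}$, are inverse to each other. Thus $G$ is the Green function of the chain with jump rates $c_{xy}$, killed at $o$, and $\mathcal E_V(G(\cdot,z),u)=u(z)-u(o)$.*

(ii) *Every $W\subset V$ is a resistance space for $R$, and $\mathcal E_W(u|_W)\le\mathcal E_V(u)$.*

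(iii) *Let $D,S\subset V$ be disjoint and nonempty. Among the functions equal to $0$ on $D$ and to $1$ on $S$, the probability of reaching $S$ before $D$ has the least energy.*

(iv) *(Foster) $\frac12\sum_{x,y}c_{xy}R(x,y)=|V|-1$.*

REMARK 2.2. A metric $R$ on a finite set which is a limit of resistance metrics $R_n$ is a resistance metric. Indeed, the conductances satisfy $c^n_{xy}\le1/R_n(x,y)$, so they converge along a subsequence, and (i) passes to the limit. Hence $G^{-1}$ is a diagonally dominant $M$-matrix, and $G$ is the Green function of the limiting chain (cf. [4], Theorem 3.6(i)). Since $G$ determines $R$, the claim follows. In particular, the completion of a resistance space is a resistance space.

For a real function $u$ on a resistance space, let $\mathcal E(u)=\sup_V\mathcal E_V(u|_V)$, where $V$ runs over the finite subsets. By (ii), this is an increasing limit. Taking $V=\{x,y\}$ for the first relation and using (i) for the second, we get

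$$(u(x)-u(y))^2\le R(x,y)\,\mathcal E(u),\qquad \mathcal E(G(\cdot,z))=\rho(z).\tag{2}$$

We write $\dim$ for the covering dimension. For the next statement see [5], Chapter 1, and, for its last equality, Morita [15].

THEOREM B. *On separable metrizable spaces, $\dim$ equals the small inductive dimension and is monotone under inclusion. A countable union of closed sets of dimension at most $k$ has dimension at most $k$. For nonempty $Y$, one has $\dim(Y\times\mathbb R)\le\dim Y+1$ and $\dim(Y\times[0,1])=\dim Y+1$.*

**3. Partitions, extension and dimension.** We denote by $B(x,\varepsilon)$ the closed ball, and by $\mathcal P(x)$ the cell of a partition $\mathcal P$ that contains $x$.

THEOREM 3.1. *Let $(X,R)$ be a finite or countable resistance space and let $\Delta>0$. There is a random partition $\mathcal P$ of $X$ into sets of diameter at most $\Delta$ such that, for all $x\in X$ and $\varepsilon>0$,*

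$$\mathbb P\big(B(x,\varepsilon)\not\subset\mathcal P(x)\big)\le 96\,\frac{\varepsilon}{\Delta}.$$

A long path shows that only the constant can be improved. The method of [13] turns this theorem into an extension theorem, in which the ambient space is arbitrary.

THEOREM 3.2. *There is an absolute constant $K$ with the following property. Let $(Y,d)$ be a metric space, and let $X\subset Y$ be a nonempty separable subset on which $d$ is a resistance metric. Every $1$-Lipschitz map from $X$ to a Banach space has a $K$-Lipschitz extension to $Y$.*

COROLLARY 3.3. (i) *For every $\Delta>0$, a network with $n$ vertices can be partitioned into sets of $R$-diameter at most $\Delta$, so that the edges between different sets have total conductance at most $96(n-1)/\Delta$.*

(ii) *Resistance spaces have Markov type $2$ with an absolute constant. That is, for every stationary reversible chain $(Z_t)_{t\in\mathbb N}$ on a finite set and every map $f$ from that set to a resistance space,*

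$$\mathbb E\,R(f(Z_t),f(Z_0))^2\le K'\,t\;\mathbb E\,R(f(Z_1),f(Z_0))^2,$$

*where $K'$ is absolute.*

REMARK 3.4. Let $m$ be the total conductance. Part (i) removes a fraction $\eta$ of it and leaves diameters $O(\eta^{-1}n/m)$. The bound in [1] is $O(\eta^{-3}n/m)$. However, resistances are computed there inside each piece, so neither statement contains the other.

We turn to the topological question. Part (i) below proves the conjecture of Hinz and Teplyaev. The form need not be local or regular, and no measure is involved.

THEOREM 3.5. *Let $X$ be a resistance space.*

(i) *If $X$ is locally compact or $\sigma$-compact, then $\dim X\le1$.*

(ii) *If $X$ is separable, then $\dim X\le2$.*

Both bounds are attained, the first by an interval and the second by the space of Section 5. We do not know whether the Assouad–Nagata dimension of resistance spaces is bounded.

**4. Proofs.** The main step for Theorem 3.1 concerns a thin annulus around the base point. We write $\operatorname{osc}_S\phi=\max_S\phi-\min_S\phi$.

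LEMMA 4.1. *Let $V=A\cup\{o\}$ be a finite resistance space. Assume that, for some $\ell\ge0$ and $s>0$,*

$$\ell+3s\le\rho(x)\le\ell+4s\qquad\text{for all }x\in A.$$

*Then there are nonnegative functions $(\phi_z,\,z\in A)$ on $A$, with sum $1$ and with supports of diameter at most $16s$, such that, for $x\in A$, $0<\varepsilon\le s$ and $S=B(x,\varepsilon)\cap A$,*

$$\sum_{z\in A}\operatorname{osc}_S\phi_z\le\frac{4\varepsilon}{s}.$$

PROOF. Let $\xi$ be the chain of the network on $V$. We write $H_S$ for the hitting time of a set $S$. For $B\subset A$, let $\tau_B$ be the exit time from $B$, and set

$$G_B(x,y)=\mathbb E_x\int_0^{\tau_B}\mathbf 1_{\{\xi_t=y\}}\,dt.$$

This function is symmetric, and $G_A=G$. We first check that, for all $w,y,y'\in A$,

$$G_B(w,y)-G_B(w,y')\le R(y,y').\tag{3}$$

By the Markov property at the hitting time of $y$, the left side is at most

$$\mathbb P_w(H_{\{y\}}<\tau_B)\,\big(G_B(y,y)-G_B(y,y')\big).$$

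By Theorem A(i) with base point $y'$, the chain started at $y$ spends a mean time $R(y,y')$ at $y$ before reaching $y'$. Hence $G_B(y,y)\le R(y,y')+G_B(y',y)$, and (3) follows by symmetry.

*The partition of unity.* Consider the finite measure $\mathbf n=\sum_{y\in A}c_{oy}\mathbb P_y$ on paths stopped at $\tau_A$. The row sums of the restriction of $L$ to $A$ are the numbers $c_{oy}$. Therefore, for every $x\in A$,

$$\mathbf n\Big(\int_0^{\tau_A}\mathbf 1_{\{\xi_t=x\}}\,dt\Big)=\sum_y c_{oy}G(y,x)=1.\tag{4}$$

For $z\in A$, let

$$B_z=\{y\in A:G(y,z)>\ell\}.$$

This set contains $z$, and each of its points satisfies

$$R(y,z)=\rho(y)+\rho(z)-2G(y,z)<8s.$$

Cut the path into segments as follows. The first segment starts at time $0$. A segment that starts at $z$ ends when the path leaves $B_z$. The next one starts at that moment, unless the path has reached $o$. Let $\mu(z)$ be the $\mathbf n$-integral of the number of segments that start at $z$. It is finite, because each segment ends with a jump. Define

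$$\phi_z(y)=\mu(z)\,G_{B_z}(z,y).$$

This function is supported in $B_z$. By the strong Markov property, it is the $\mathbf n$-integral of the time spent at $y$ during the segments that start at $z$. Thus (4) gives $\sum_z\phi_z=1$.

*The oscillation.* Fix $x$, $\varepsilon$ and $S$ as in the statement, and let $p(z)=\mathbb P_z(H_S<\tau_{B_z})$. For $y\in S$,

$$G_{B_z}(z,y)=\mathbb E_z\big[G_{B_z}(\xi_{H_S},y);\,H_S<\tau_{B_z}\big].$$

Since $S$ has diameter at most $2\varepsilon$, (3) gives $\operatorname{osc}_S\phi_z\le2\varepsilon\,\mu(z)p(z)$. It remains to prove that

$$\sum_{z\in A}\mu(z)p(z)\le\frac2s.\tag{5}$$

We split the sum according to the set $D=\{z\in V:G(x,z)<\ell+s\}$, which contains $o$.

Let $z\notin D$. Then $x\in B_z$, and $G(\cdot,z)\le\ell$ on $V\setminus B_z$. Consequently,

$$G_{B_z}(z,x)=G_{B_z}(x,z)=G(x,z)-\mathbb E_x\,G(\xi_{\tau_{B_z}},z)\ge s.$$

It follows that

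$$\sum_{z\notin D}\mu(z)\le\frac1s\sum_z\phi_z(x)=\frac1s.\tag{6}$$

The sum of $\mu(z)p(z)$ over $D\cap A$ is the $\mathbf n$-integral of the number of segments that start in $D$ and visit $S$. By (1), we have $G(x,\cdot)\ge\rho(x)-\varepsilon\ge\ell+2s$ on $S$, so $S$ and $D$ are disjoint. Each of these segments therefore contains a jump out of $D$ after which the path reaches $S$ before $D$. Different segments give different jumps.

Let $f(w)=\mathbb P_w(H_S<H_D)$. By (4), the $\mathbf n$-integral of the number of jumps from $w\in A$ to $w'$ is $c_{ww'}$. The Markov property gives

$$\sum_{z\in D\cap A}\mu(z)p(z)\le\sum_{w\in D}\sum_{w'}c_{ww'}f(w')=\sum_{w\in V}(f(w)-1)Lf(w)=\mathcal E_V(f).$$

Here we have used that $f=0$ on $D$, that $f=1$ on $S$, and that $Lf=0$ elsewhere.

Now let

$$g=\min\big\{1,\,(G(x,\cdot)-\ell-s)_+/s\big\}.$$

This function is $0$ on $D$ and $1$ on $S$. It is a nondecreasing $(1/s)$-Lipschitz function of $G(x,\cdot)$. By Theorem A(iii), a comparison edge by edge, and Theorem A(i),

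$$\mathcal E_V(f)\le\mathcal E_V(g)\le\frac1s\,\mathcal E_V(G(x,\cdot),g)=\frac{g(x)-g(o)}s=\frac1s.$$

Together with (6), this proves (5). □

PROOF OF THEOREM 3.1. Assume first that $X$ is finite, and let $s=\Delta/16$. We may suppose that $\varepsilon\le s$, since the bound is trivial otherwise. Attach a new point $o$ to one vertex by an edge of resistance $4s$. The resistances in $X$ do not change, and $\rho\ge4s$ on $X$.

As in [11], we begin with random annuli. Let $\theta$ be uniform on $[0,s)$ and set

$$A_j=\{x\in X:\theta+js\le\rho(x)<\theta+(j+1)s\},\qquad j\in\mathbb Z.$$

Since $\rho$ is $1$-Lipschitz, $B(x,\varepsilon)$ meets more than one annulus with probability at most $2\varepsilon/s$.

If $A=A_j$ is nonempty, then $\ell=\theta+(j-3)s$ is positive. By Theorem A(ii), Lemma 4.1 applies to $A\cup\{o\}$, equipped with its own network. We round the resulting partition of unity by the method of Kleinberg and Tardos [12]. Let $(z_k,t_k)$, $k\ge1$, be independent and uniform on $A\times[0,1]$. Give each $y\in A$ the label

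$$\min\{k:t_k<\phi_{z_k}(y)\},$$

which is almost surely finite. The cells are the sets of points in the same annulus with the same label. Each lies in the support of some $\phi_z$, so its diameter is at most $\Delta$.

Condition on a value of $\theta$ for which $S=B(x,\varepsilon)$ lies in one annulus. The first index that labels a point of $S$ labels all of $S$ with probability

$$\frac{\sum_z\min_S\phi_z}{\sum_z\max_S\phi_z}\ge1-\frac{4\varepsilon}s,$$

because the denominator is at least $1$. The ball is thus split with total probability at most $6\varepsilon/s=96\varepsilon/\Delta$.

If $X$ is countably infinite, partition its first $n$ points in this way and leave the others as singletons. The equivalence relations on $X$ form a compact subset of $\{0,1\}^{X\times X}$, so the laws have a weak limit point. The bound on diameters holds for the limit. The probability bound holds for each finite subset of $B(x,\varepsilon)$, and hence for the whole ball. □

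PROOF OF THEOREM 3.2. We follow the construction of Lee and Naor [13]. Let $f$ be the given map, extended by continuity to the closure of $X$. Set $\delta(y)=d(y,X)$, and fix an enumerated countable dense subset $X_0$ of $X$.

For each $r\in\{2^k:k\in\mathbb Z\}$, take the partition of $X_0$ given by Theorem 3.1 with $\Delta=1152r$. For a cell $C$, let $x_C$ be its first point, and let

$$C^\circ=\{x\in C:B(x,6r)\cap X_0\subset C\}.$$

A given point of $X_0$ belongs to one of the sets $C^\circ$ with probability at least $1/2$. When $C^\circ$ is nonempty, define on $Y$

$$\psi_{r,C}(y)=\min\Big\{1,\ \Big(\frac{4\delta(y)}r-1\Big)_+,\ \Big(3-\frac{d(y,C^\circ)}r\Big)_+\Big\}.$$

This function is $(4/r)$-Lipschitz. For fixed $r$ and $y$, it is positive for at most one cell, since different sets $C^\circ$ are at distance at least $6r$. If it is positive at $y$, then

$$\delta(y)/3<r<4\delta(y),\qquad d(y,x_C)\le1155r\le a\,\delta(y),\tag{7}$$

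where $a=4620$.

Let $\delta(y)>0$. Choose $r$ with $r/2\le\delta(y)\le r$, and $x\in X_0$ with $d(x,y)\le2r$. If $x\in C^\circ$, then $\psi_{r,C}(y)=1$. Hence $W(y)=\sum_r\mathbb E\sum_C\psi_{r,C}(y)$ is at least $1/2$. We define

$$F(y)=\frac1{W(y)}\sum_r\mathbb E\sum_C\psi_{r,C}(y)f(x_C).$$

By (7), this is an average of a bounded countable family of vectors. Where $\delta=0$ we set $F=f$.

Take distinct $y,y'$, and write $t=d(y,y')$ and $\delta=\delta(y)\ge\delta(y')$. If $t\ge\delta/2$, choose $x\in X$ with $d(x,y)\le3t$. Comparing $F(y)$ and $F(y')$ with $f(x)$ by means of (7), we obtain

$$\|F(y)-F(y')\|\le(4a+7)t.$$

If $t<\delta/2$, only the scales $r>\delta/6$ contribute at $y$ or $y'$, each with at most two cells. Therefore

$$\sum_r\mathbb E\sum_C|\psi_{r,C}(y)-\psi_{r,C}(y')|\le\sum_{r>\delta/6}\frac{8t}r\le\frac{96t}\delta.$$

Since $W\ge1/2$, the two normalized families of weights differ by at most $384t/\delta$ in $L^1$. Choose $x\in X$ with $d(x,y)\le2\delta$. All the points $x_C$ involved are within $(a+3)\delta$ of $x$. Subtracting $f(x)$ from both averages gives

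$$\|F(y)-F(y')\|\le384(a+3)t.$$

Thus $K=2\cdot10^6$ suffices. □

For the corollary we need a result of Ding, Lee and Peres [3].

THEOREM C. *Suppose that, for each $\tau>0$, a metric space has a $1$-Lipschitz map into a Hilbert space which sends points at distance at least $\tau$ to points at distance at least $\tau/M$. Then the space has Markov type $2$, with a constant that depends only on $M$.*

PROOF OF COROLLARY 3.3. In Theorem 3.1, two points $x,y$ are separated with probability at most $96R(x,y)/\Delta$. Multiplying by $c_{xy}$ and summing with Theorem A(iv) gives (i).

For (ii), we may assume that $X$ is finite, and we use the map of Rao [16]. Take the partition with $\Delta=\tau/2$, give its cells independent fair bits $b_C$, and set

$$\varphi(x)=b_{\mathcal P(x)}\min\{\tau,R(x,X\setminus\mathcal P(x))\}.$$

Every realization of $\varphi$ is $1$-Lipschitz. If $R(x,y)\ge\tau$, then $x$ and $y$ lie in different cells. With probability at least $1/8$, we then have $\varphi(x)\ge\tau/384$ and $\varphi(y)=0$. Theorem C applies to $\varphi$, viewed as a map into $L^2(\mathbb P)$. □

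Theorem 3.5 rests on the fact that two functions of finite energy cannot fill a set of positive area.

LEMMA 4.2. *Let $X$ be a separable resistance space, and let $u,v$ have finite energy. The image of $\Phi=(u,v):X\to\mathbb R^2$ has Lebesgue measure zero.*

PROOF. We use the sup norm on $\mathbb R^2$. For each closed square $Q$ of the grid of mesh $2^{-k}$, set

$$\beta_Q(p)=\big(1-2^k\operatorname{dist}(p,Q)\big)_+.$$

At most nine of these functions are positive at a given point. Hence

$$\sum_Q(\beta_Q(p)-\beta_Q(p'))^2\le18\cdot4^k\,\|p-p'\|^2.$$

Apply this on each edge of the network of a finite set $V\subset X$. Since the conductances are nonnegative and the energies increase with $V$, we obtain

$$\sum_Q\mathcal E(\beta_Q\circ\Phi)\le4^k e,\qquad\text{where } e=18(\mathcal E(u)+\mathcal E(v)).$$

Fix $M>0$, and let $T_k$ be the union of the squares for which $\mathcal E(\beta_Q\circ\Phi)>M$. Its area is at most $e/M$.

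Let $U\subset X$ have diameter less than $1/M$. Suppose that $\Phi(x)\notin T_k$ for some $x\in U$, and let $Q$ be a square containing $\Phi(x)$. By (2), every $y\in U$ satisfies

$$\big(1-\beta_Q(\Phi(y))\big)^2\le R(x,y)\,M<1.$$

Thus $\beta_Q>0$ on $\Phi(U)$, and $\Phi(U)$ has diameter at most $3\cdot2^{-k}$. Consequently, either $\Phi(U)$ has at most one point, or $\Phi(U)\subset T_k$ for all large $k$.

Countably many such sets $U$ cover $X$. Apart from a countable set, $\Phi(X)$ is therefore contained in $\liminf_kT_k$, whose area is at most $e/M$ by Fatou's lemma. Let $M$ tend to infinity. □

PROOF OF THEOREM 3.5. Let $X$ be separable and nonempty. Fix a base point and a dense sequence $(z_j)$, and put $u_j=G(\cdot,z_j)$. These functions are continuous and have finite energy, by (1) and (2).

By Lemma 4.2, the set $(u_i,u_j)(X)+\mathbb Q^2$ is null. Choosing numbers $t_j$ independently and uniformly in $[0,1]$, we can arrange that it does not contain $(t_i,t_j)$, simultaneously for all $i\ne j$. The continuous map $\Psi=(u_j-t_j)_j$ then takes its values in the Nöbeling-type space

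$$N=\{p\in\mathbb R^{\mathbb N}:\text{at most one coordinate of }p\text{ is rational}\}.$$

We have $\dim N\le1$. Indeed, the finite intersections of sets $\{q<p_j<q'\}$, with $q,q'$ rational, form a base of $N$. The boundary of such a set is contained in finitely many closed sets $\{p\in N:p_j=q\}$ with $q$ rational. Each of these is a product of copies of the irrationals, and so has dimension zero.

The map $\Psi$ is injective. If $\Psi(x)=\Psi(y)$, then $G(x,\cdot)=G(y,\cdot)$ by density, and so

$$R(x,y)=G(x,x)+G(y,y)-2G(x,y)=0.$$

Every compact subset of $X$ therefore embeds in $N$. By Theorem B, this proves (i) for $\sigma$-compact spaces. A locally compact metric space is a disjoint union of open $\sigma$-compact subsets, so (i) follows for it as well.

For (ii), consider the continuous map $(\Psi,\rho):X\to N\times\mathbb R$. If the images of a sequence $(x_n)$ converge to the image of $x$, then, for every $j$,

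$$R(x_n,z_j)=\rho(x_n)+\rho(z_j)-2u_j(x_n)\longrightarrow R(x,z_j).$$

Hence $\limsup_nR(x_n,x)\le2\inf_jR(x,z_j)=0$. The map is thus an embedding, and $\dim X\le2$ by Theorem B. □

**5. The case of spaces that are not locally compact.** The additional coordinate $\rho$ in the last argument can raise the dimension. Our example contains the product of an interval with a version of the space of Erdős [6].

PROPOSITION 5.1. *There is a complete separable resistance space of dimension two.*

PROOF. For a binary word $w$ of length $n\ge1$ with last letter $w_n$, let $w^-$ be the word obtained by deleting that letter, and put $r_w=w_n/n+2^{-n}$. For the empty word, put $r_w=1$. Set $h_n=16^{-n^2}$. Then

$$2^{-n}\le r_w\le2,\qquad\sum_{m>n}4^mh_m\le h_n/3.\tag{8}$$

*The network.* To each word $w$ of length $n$ we attach a wire $\{w\}\times[0,1]$, with resistance $r_w/h_n$ per unit length. For $n\ge1$ and each $t\in h_n\mathbb Z\cap[0,1]$, we join $(w,t)$ to $(w^-,t)$ by a rung of resistance $r_w$. A piecewise linear function $u$ has energy $(h_n/r_w)\int_0^1(u')^2$ on the wire of $w$.

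The words of length at most $m$ give a finite system of wires and rungs, and its effective resistance decreases with $m$. Let $R$ be the limit, defined on the union of the wires.

From $(w,t)$, go to the nearest rung, cross it, and return to the coordinate $t$. The resistance of this path is at most $2r_w+2h_n/h_{n-1}$, so

$$R((w,t),(w^-,t))\le3r_w.\tag{9}$$

For lower bounds we use two test functions. The coordinate $t$ has energy at most $\sum_n4^nh_n\le4/3$. Therefore

$$R((v,t),(v',t'))\ge\tfrac34(t-t')^2.\tag{10}$$

Next, let $\Pi$ be the set of prefixes of $v$, including $v$ itself, that are not prefixes of $v'$, and put $\lambda=\sum_{w\in\Pi}r_w$. For $w\in\Pi$ of length $n$, let $f_w$ be equal to $r_w(1-|\cdot-t|/h_n)_+$ on the wires of $w$ and of its descendants, and to zero elsewhere.

The energy of $f_w$ is at most $2r_w$ on the wire of $w$, and at most $r_w$ on the rungs from $w$ to $w^-$. These sets of edges are disjoint for different $w$. The remaining energy of $f_w$ is carried by the wires of the strict descendants of $w$. By (8), it is at most

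$$\frac{2r_w^2}{h_n}\sum_{m>n}4^mh_m\le r_w^2.$$

By the triangle inequality, $\sum_{w\in\Pi}f_w$ has energy at most $(\sqrt{3\lambda}+\lambda)^2$. It equals $\lambda$ at $(v,t)$ and $0$ at $(v',t')$. Hence

$$R((v,t),(v',t'))\ge\frac{\lambda}{(\sqrt3+\sqrt\lambda)^2}.\tag{11}$$

By (10) and (11), $R$ separates points. By Remark 2.2, it is a resistance metric, and its completion $X$ is a resistance space. There are countably many wires, so $X$ is separable.

*An embedded product.* Let $E$ be the set of $\omega\in\{0,1\}^{\mathbb N}$ with $\sum_n\omega_n/n<\infty$. Define $d(\omega,\omega')$ as the sum of $r_w$ over the words that are prefixes of exactly one of $\omega,\omega'$.

For $\omega\in E$, (9) shows that $(\omega_1\cdots\omega_n,t)$ converges in $X$, uniformly in $t$, to a point $\iota(\omega,t)$. Thus $\iota$ is continuous in $t$. By (9) again, it is $3$-Lipschitz in $\omega$, so it is jointly continuous. The bounds (10) and (11) pass to the limit, and (11) can be used with the two points in either order. They show that $\iota$ is injective and has a continuous inverse. Hence $X$ contains a homeomorphic copy of $E\times[0,1]$.

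*The dimension.* The argument of Erdős gives $\dim E\ge1$. Suppose that the zero sequence has a bounded neighborhood $U$ which is both open and closed. Start from the zero sequence and, for $n=1,2,\ldots$, change the $n$th coordinate to $1$ if the result is still in $U$.

Since $U$ is bounded, these points converge to some $\omega\in E$, and $\omega\in U$ because $U$ is closed. Since $\sum1/n$ diverges, infinitely many changes are rejected. The rejected points lie outside $U$, and they also converge to $\omega$. This contradicts the fact that $U$ is open.

By Theorem B, $\dim X\ge\dim E+1\ge2$. Equality follows from Theorem 3.5(ii). □
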